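\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs,cite}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\KI}{\mathsf{K}_\mathsf{I}}
\newcommand{\KD}{\mathsf{K}_\mathsf{D}}
\newcommand{\len}[1]{\mathsf{len}(#1)}
\newcommand{\out}{\mathsf{Out}}
\newcommand{\pred}{\mathsf{Pred}}
\newcommand{\bfa}{{\boldsymbol a}}
\newcommand{\bfe}{{\boldsymbol e}}
\newcommand{\bfh}{{\boldsymbol h}}
\newcommand{\bfu}{{\boldsymbol u}}
\newcommand{\bfv}{{\boldsymbol v}}
\newcommand{\bfw}{{\boldsymbol w}}
\newcommand{\bfx}{{\boldsymbol x}}
\newcommand{\bfy}{{\boldsymbol y}}
\newcommand{\bfz}{{\boldsymbol z}}
\newcommand{\bfsig}{{\boldsymbol \sigma}}

\newtheorem{defn}{Definition}
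\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

\title{Asymptotically Perfect Covering Codes\\ for Insertions or Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A code of length $n$ is $R$-insertion-covering if every word of length $n+R$ contains a codeword as a subsequence, and $R$-deletion-covering if every word of length $n-R$ is a subsequence of a codeword. Lenz, Rashtchian, Siegel, and Yaakobi determined the minimum size of such codes up to a factor of $7$ for one insertion and up to a factor of $O(R\log R)$ in general. We remove these factors. For every fixed alphabet and every fixed radius, we prove that both kinds of codes exist with size $1+o(1)$ times the sphere-covering bound as $n\to\infty$. It follows that the Tur\'an density $t(r+R,r)$ is asymptotic to $1/\binom{r+R}{R}$ as $r\to\infty$, which was previously known only up to a factor of $4$ even for $R=1$. We also obtain the asymptotic size of optimal asymmetric binary covering codes of any fixed radius.
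\end{abstract}

\section{Introduction}

The sphere-covering bound is the size that a covering code would have if the balls around its codewords did not overlap. A basic question about any covering problem is whether this bound can be approached~\cite{CHLL}. The ratio between the size of a code and the bound is called its density. In the Hamming space over a finite field, codes of radius one can have density tending to $1$~\cite{KP}. For a general fixed radius $R$, the best known asymptotic density is of order $R\log R$~\cite{KSV}.

This paper concerns the same question for insertions and for deletions. Lenz, Rashtchian, Siegel, and Yaakobi~\cite{LRSY} proved sphere-covering bounds for both operations over a $q$-ary alphabet. They showed that density $7$ is achievable for one insertion, that asymptotic density $(q-1)/\lfloor q/2\rfloor$ is achievable for one deletion, and that passing to radius $R\geq2$ costs at most a further factor of
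\[
c_R=\mathrm{e}\big(R\log R+\sqrt{2R\log R}+1\big).
\]
To our knowledge, the optimal asymptotic density over a fixed alphabet has been determined in just one case. This is the case of a single binary deletion, for which the Varshamov--Tenengolts codes are perfect~\cite{Lev}.

Later progress has concentrated on growing alphabets. Xie, Sun, and Ge~\cite{XSG} found the asymptotic size of optimal deletion-covering codes when the length is fixed and $q\to\infty$, and they strengthened the lower bound for insertions in that regime. Pikhurko, Verbitsky, and Zhukovskii~\cite{PVZ} related insertion-covering codes over large alphabets to \emph{Tur\'an systems}. These are families of $r$-subsets of a ground set such that every $s$-subset contains a member of the family. Let $t(s,r)$ be the limit, as the ground set grows, of the smallest possible fraction of $r$-subsets in such a family. Double counting gives $\binom{r+R}{R}\,t(r+R,r)\geq1$. De Caen conjectured that this product is unbounded for $R=1$. Pikhurko~\cite{Pik} disproved the conjecture, obtaining for large $r$ the upper bound $4.911$ when $R=1$, and a bound growing as $(1+o(1))R\ln R$ in general. Gao, Kuang, Pikhurko, and Wang~\cite{GKPW} recently reduced the constants to $4$ for $R=1$ and $8$ for $R=2$.

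\begin{table}[t]
\centering
\caption{Upper bounds on the optimal asymptotic density for fixed $q$ and $R$. The lower bound is $1$ in every row.}
\label{tab:results}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lcccl}
\toprule
Covering Type & Previous Bound & Reference & This Paper & \\
\midrule
$1$-insertion & $7$ & \cite{LRSY} & $1$ & Theorem~\ref{thm:main}\\
$R$-insertion, $R\geq2$ & $7c_R$ & \cite{LRSY} & $1$ & Theorem~\ref{thm:main}\\
\midrule
$1$-deletion, $q\geq3$ & $(q-1)/\lfloor q/2\rfloor$ & \cite{LRSY} & $1$ & Theorem~\ref{thm:main}\\
$R$-deletion, $R\geq2$ & $c_R(q-1)/\lfloor q/2\rfloor$ & \cite{LRSY} & $1$ & Theorem~\ref{thm:main}\\
\midrule
Tur\'an $(r+1,r)$ & $4$ & \cite{GKPW} & $1$ & Corollary~\ref{cor:turan}\\
Tur\'an $(r+2,r)$ & $8$ & \cite{GKPW} & $1$ & Corollary~\ref{cor:turan}\\
Tur\'an $(r+R,r)$, large $R$ & $(1+o(1))R\ln R$ & \cite{Pik} & $1$ & Corollary~\ref{cor:turan}\\
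\bottomrule
\end{tabular}
\end{table}

\subsection{Our Results}

We show that the sphere-covering bounds are asymptotically exact. For all fixed $q\geq2$ and $R\geq1$, the smallest $R$-insertion-covering and $R$-deletion-covering codes of length $n$ have sizes
\[
(1+o(1))\frac{R!\,q^{n+R}}{(q-1)^Rn^R}
\qquad\text{and}\qquad
(1+o(1))\frac{R!\,q^{n}}{(q-1)^Rn^R},
\]
respectively (Theorem~\ref{thm:main}). The insertion case implies that the counting bounds for Tur\'an $(r+R,r)$-systems and for asymmetric binary covering codes are asymptotically exact as well (Corollary~\ref{cor:turan}). Table~\ref{tab:results} compares these results with earlier ones. All of them are derived from one covering theorem for Cartesian powers of graded digraphs (Theorem~\ref{thm:product}).

\subsection{Overview of Our Techniques}

We call the words to be covered \emph{targets}. The recursion used in~\cite{CEK,KSV,LRSY} turns a code that misses few targets into a covering code at little cost. It therefore suffices to cover a $1-o(1)$ fraction of the targets at density $1+o(1)$. Independent sampling cannot do this, since at density $1$ it misses about a $1/\mathrm{e}$ fraction. The usual remedy is R\"odl's nibble~\cite{Rodl}, which selects codewords in rounds and admits a codeword only if its ball is still uncovered. Here, however, a ball has order $n^R$ elements. After one round of independent sampling, essentially no ball is still uncovered.

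We overcome this by correlating the choices. A word is cut into a bounded number of long segments, each segment receives a \emph{label}, and all words with the same labels share one random variable. The labels behave differently in the two directions of an edit. Different edits of a target segment lead to different labels, whereas undoing an edit in a codeword segment leads to only boundedly many labels. At the level of labels, a ball thus has bounded size, while a target still has many ways of being covered. Our label is the kernel of a random binary matrix restricted to a set of columns that encodes the segment. Such kernels were used by Pikhurko, Yang, and Zhu~\cite{PYZ} for a packing-type Tur\'an problem, and a related use of linear dependence appears in the work of Ellis, Ivan, and Leader~\cite{EIL}.

Labels alone do not reveal whether a target has been covered. To decide this, one must also read the segments that earlier rounds tried to edit. We therefore fix a \emph{schedule}, depending only on the segment lengths, under which every attempt to cover a target edits segments that no earlier attempt has read. The schedule is built from random translates of a discrete simplex, a classical source of sets with few sums and many differences~\cite{HRY}. Given labels and a schedule, the nibble can be analyzed by a short second-moment argument. Between rounds we reweight the surviving codewords, in the spirit of the hypergraph covering theorem of Ford, Green, Konyagin, Maynard, and Tao~\cite{FGKMT}.

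Section~\ref{sec:def} fixes notation and recalls the lower bounds. Section~\ref{sec:product} proves the theorem for graded digraphs. Section~\ref{sec:codes} applies it to insertions and deletions, and Section~\ref{sec:conc} lists some open questions.

\section{Notations, Definitions, and Preliminaries}\label{sec:def}

Let $\Sigma_q=\{0,\dots,q-1\}$ and $[B]=\{1,\dots,B\}$. We write $\len{\bfx}$ for the length of a word, and $S\otimes T$ for the set of concatenations of a word in $S$ with a word in $T$. For $I\subseteq[B]$, the indicator vector of $I$ is $\bfe_I\in\Z^B$.

\begin{defn}
A code $\C\subseteq\Sigma_q^n$ is {\bf $R$-insertion-covering} if each word in $\Sigma_q^{n+R}$ has a subsequence in $\C$. It is {\bf $R$-deletion-covering} if each word in $\Sigma_q^{n-R}$ has a supersequence in $\C$. The minimum sizes of such codes are $\KI^q(n,R)$ and $\KD^q(n,R)$.
\end{defn}

We will match the following lower bounds.

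\begin{thm}[{\cite[Theorems 1 and 3]{LRSY}}]\label{thm:lower}
For fixed $q\geq2$ and $R\geq1$, as $n\to\infty$,
\[
\KI^q(n,R)\geq(1-o(1))\frac{R!\,q^{n+R}}{(q-1)^Rn^R},
\qquad
\KD^q(n,R)\geq(1-o(1))\frac{R!\,q^{n}}{(q-1)^Rn^R}.
\]
\end{thm}

The next definition lets us treat both operations together. Edges always point from targets toward codewords.

\begin{defn}
A {\bf graded digraph} is a finite digraph $\Gamma$ without multiple edges, together with a {\bf level} function $h:\Gamma\to\Z$ such that $h(x)=h(y)+1$ for every edge $y\to x$. We identify $\Gamma$ with its vertex set and write $\out(y)=\{x:y\to x\}$. In the {\bf power} $\Gamma^M$, an edge changes one coordinate along an edge of $\Gamma$, and the level of a vertex is the sum of the levels of its coordinates. For a fixed radius $R$, we say that $\bfx\in\Gamma^M$ {\bf covers} $\bfy\in\Gamma^M$ if they differ in exactly $R$ coordinates and $y_j\to x_j$ in each of these coordinates.
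\end{defn}

\section{Almost-Covering Codes in Powers of Graded Digraphs}\label{sec:product}

The goal of this section is the following theorem.

\begin{thm}\label{thm:product}
Let $\Gamma$ be a graded digraph and let $\nu$ be a probability distribution on $\Gamma$ with $d=\sum_b\nu(b)|\out(b)|>0$. Fix $R\geq1$ and $\epsilon>0$. For all sufficiently large $M$, there is a set $\C\subseteq\Gamma^M$ with
\[
\nu^M(\C)\leq(1+\epsilon)\frac{R!}{(dM)^R}
\]
such that the vertices not covered by $\C$ have $\nu^M$-measure at most $\epsilon$.
\end{thm}

We will regard $\Gamma^M$, up to a few spare coordinates, as $G^B$, where $G=\Gamma^m$ and $B$ is a large constant. Lemma~\ref{lem:labels} labels the vertices of $G$. Lemma~\ref{lem:schedule} constructs a schedule on the level vectors in $\Z^B$. Lemma~\ref{lem:select} uses the two structures to select the codewords, and the theorem then follows by averaging.

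\subsection{Labels}

\begin{defn}
Let $G$ be a graded digraph, let $\sigma$ be a map defined on $G$, and let some vertices of $G$ be declared {\bf active}. For a label $a$, put
\[
\pred(a)=\{\sigma(y): y\text{ is active and }\sigma(x)=a\text{ for some }x\in\out(y)\}.
\]
These data form a {\bf labeling of width $\omega$} if the following hold.
\begin{itemize}
\item[(L1)] The label $\sigma(y)$ determines the level $h(y)$.
\item[(L2)] If $y$ is active, then $\sigma$ is injective on $\out(y)$.
\item[(L3)] $|\pred(a)|\leq\omega$ for every label $a$.
\item[(L4)] If $y$ is active and $a\neq\sigma(y)$, then at most $\omega$ vertices $x\in\out(y)$ satisfy $a\in\pred(\sigma(x))$.
\end{itemize}
\end{defn}

The point of the next lemma is that the width does not depend on $m$.

\begin{lemma}\label{lem:labels}
For every graded digraph $\Gamma$ and every $\gamma>0$, there is an integer $\omega\geq1$ such that, for all sufficiently large $m$, the digraph $G=\Gamma^m$ has a random labeling of width $\omega$ in which each vertex is active with probability at least $1-\gamma$.
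\end{lemma}

\begin{proof}
We first encode vertices by sets. Shift the levels of $\Gamma$ so that they lie in $\{0,\dots,H\}$, and let $c=|\Gamma|$ and $\Omega=[m]\times\{0,\dots,H\}\times\Gamma$. For $y\in G$, define
\[
\Omega(y)=\{(j,i,b)\in\Omega:i<h(y_j)\}\cup\{(j,h(y_j),y_j):j\in[m]\}.
\]
Then $|\Omega(y)|=c\,h(y)+m$. If an edge $y\to x$ changes coordinate $j$, then $\Omega(y)\subseteq\Omega(x)$, and every element of $\Omega(x)\setminus\Omega(y)$ has first entry $j$. The element $(j,h(x_j),x_j)$ of $\Omega(x)$ lies neither in $\Omega(y)$ nor in $\Omega(x')$ for any other $x'\in\out(y)$.

Fix a positive integer $\ell$ with $1/\ell+2^{-\ell}\leq\gamma$, and let $m>(c+1)\ell$. Partition $\Z$ into bands of $\ell$ consecutive integers, using a uniformly random offset. For each band $[h_0,h_0+\ell)$ that contains a level of $G$, choose a uniformly random linear map
\[
\phi_{h_0}:\F_2^{\Omega}\to\F_2^{\,ch_0+m-\ell}.
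\]
The dimension on the right is positive because $h_0>-\ell$. For a vertex $y$ whose level lies in this band, set
\[
K(y)=\ker\phi_{h_0}\cap\F_2^{\Omega(y)},\qquad \sigma(y)=(h(y),K(y)),
\]
where $\F_2^{\Omega(y)}$ is the space of vectors supported on $\Omega(y)$. Declare $y$ active if $h(y)+1$ lies in the same band and $\phi_{h_0}$ is surjective on $\F_2^{\Omega(y)}$. The first condition fails with probability $1/\ell$. By a union bound over the nonzero linear functionals on the codomain, the second fails with probability at most $2^{ch_0+m-\ell-|\Omega(y)|}\leq2^{-\ell}$.

Suppose that $y$ is active and $y\to x$. Then $\phi_{h_0}$ is surjective on $\F_2^{\Omega(x)}$ too, and hence
\begin{equation}\label{eq:dim}
\dim K(y)=\ell+c(h(y)-h_0),\qquad K(y)\subseteq K(x),\qquad \dim K(x)\leq(c+1)\ell.
\end{equation}
Let $\omega$ be the number of subspaces of $\F_2^{(c+1)\ell}$, and note that $\omega\geq c$. Property (L1) is immediate, and (L3) follows from~\eqref{eq:dim}.

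For (L2), let $y$ be active and let $y\to x$ change coordinate $j$. By surjectivity, the unit vector at $(j,h(x_j),x_j)$ has the same image as some vector in $\F_2^{\Omega(y)}$. Their sum lies in $K(x)$. It does not lie in $K(x')$ for any other $x'\in\out(y)$, since it is not supported on $\Omega(x')$.

For (L4), we may assume that $a=\sigma(y')$ for an active $y'$ with $h(y')=h(y)$, as otherwise no $x$ qualifies. By~\eqref{eq:dim}, the distinct spaces $K(y')$ and $K(y)$ have equal dimension, so there is a vector in $K(y')\setminus K(y)$. This vector lies in $\ker\phi_{h_0}$, so its support contains some $(j,i,b)\notin\Omega(y)$. If $x\in\out(y)$ and $a\in\pred(\sigma(x))$, then $K(y')\subseteq K(x)$ and thus $(j,i,b)\in\Omega(x)$. The edge $y\to x$ must therefore change coordinate $j$, which leaves at most $c$ choices for $x$.
\end{proof}

\subsection{Schedules}

From now on $N=\binom BR$, and the letter $I$ always denotes an $R$-subset of $[B]$.

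\begin{defn}
A {\bf $\Lambda$-schedule} on $\Z^B$ consists of sets $A,W\subseteq\Z^B$, a set $J(\bfu)\subseteq[B]$ for each $\bfu\in A$, and a list $I_1,\dots,I_\Lambda$ for each $\bfw\in W$. For every $\bfw\in W$, the points $\bfu_k=\bfw+\bfe_{I_k}$ must lie in $A$ and satisfy
\begin{itemize}
\item[(S1)] $I_k\cap J(\bfu_k)=\emptyset$ for all $k$;
\item[(S2)] $I_i\cup J(\bfu_i)\subseteq J(\bfu_k)$ for all $i<k$.
\end{itemize}
\end{defn}

Informally, a target with level vector $\bfw$ gets $\Lambda$ attempts to be covered. The $k$th attempt edits the coordinates in $I_k$ and reads the coordinates in $J(\bfu_k)$ in full. The following lemma achieves this with $A$ of density about $\Lambda/N$.

\begin{lemma}\label{lem:schedule}
For every $R\geq1$ and $0<\delta<1/6$, there is an integer $\Lambda\geq\delta^{-2}$ such that, for all sufficiently large $B$, there is a random $\Lambda$-schedule with
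\[
\PP[\bfu\in A]\leq(1+6\delta)\frac{\Lambda}{N}\quad\text{and}\quad\PP[\bfw\in W]\geq1-\delta\qquad\text{for all }\bfu,\bfw\in\Z^B.
\]
\end{lemma}

\begin{proof}
Choose an integer $\tau$ so large that $\Lambda=\lceil(1-3\delta)\delta\tau\rceil$ is at least $\delta^{-2}$, and that a binomial variable with parameters $\tau$ and $(1-2\delta)\delta$ is less than $\Lambda$ with probability at most $\delta/2$. Neither $\tau$ nor $\Lambda$ depends on $B$.

Let $Q_j$ be the set of nonnegative vectors in $\Z^B$ with coordinate sum $j$, so that $|Q_j|=\binom{B+j-1}{j}$. Put $r=\lfloor\delta B/R\rfloor$. For each round $s\in[\tau]$, form $Z_s\subseteq\Z^B$ by including each point with probability $\delta/(N|Q_r|)$, all choices being independent. Let
\[
A_s=Z_s+Q_r,\qquad A=A_1\cup\dots\cup A_\tau.
\]
Then $\PP[\bfu\in A_s]\leq\delta/N$, and so $\PP[\bfu\in A]\leq\tau\delta/N\leq(1+6\delta)\Lambda/N$.

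\emph{Most points get enough attempts.} Say that $\bfw$ is \emph{hit} in round $s$ if $\bfw+\bfe_I\in A_s$ for some $I$. This happens if $Z_s$ contains a point $\bfw+\bfe_I-\bfv$ with $\bfv\in Q_r$. The pairs $(I,\bfv)$ in which $\bfv$ vanishes on $I$ give distinct points, and their number is
\[
N\binom{B-R+r-1}{r}=N|Q_r|\prod_{i=1}^R\frac{B-i}{B+r-i}.
\]
As $B\to\infty$, the product tends to $(1+\delta/R)^{-R}>1-\delta$. For large $B$, the point $\bfw$ is therefore hit in each round with probability at least $1-\mathrm{e}^{-\delta(1-\delta)}\geq(1-2\delta)\delta$. The rounds are independent, so with probability at least $1-\delta/2$ it is hit in at least $\Lambda$ rounds.

\emph{Few coordinates are read.} For all $\bfu\in\Z^B$, define $J_s(\bfu)$ recursively as the union of the sets $I'\cup J_{s'}(\bfu')$ over all $s'<s$ and all $I,I'$ such that
\[
\bfu'=\bfu-\bfe_I+\bfe_{I'}\in A_{s'}.
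\]
Here $I$ and $I'$ may intersect or coincide, and $J_1(\bfu)=\emptyset$. The set $J_s(\bfu)$ depends only on rounds before $s$, and its distribution does not depend on $\bfu$. With $\kappa=1+R/\delta$, we claim that
\begin{equation}\label{eq:J}
\E|J_s(\bfu)|\leq C_0:=R\,2^\tau\kappa^{R\tau^2}.
\end{equation}
To see this, unfold the recursion. Every element of $J_s(\bfu)$ belongs to the last set $I'_p$ of a chain with rounds $s>s_1>\dots>s_p$ and sets $I_l,I'_l$ such that $\bfu+\sum_{l\leq j}(\bfe_{I'_l}-\bfe_{I_l})\in A_{s_j}$ for all $j\in[p]$. Adding back the vectors $\bfe_{I_l}$ gives
\begin{equation}\label{eq:chain}
\bfu+\bfe_{I'_1}+\dots+\bfe_{I'_j}\in Z_{s_j}+Q_{r+jR}\qquad\text{for all }j\in[p],
\end{equation}
a condition that no longer involves $I_1,\dots,I_p$. For $i\geq r$ we have $|Q_{i+1}|/|Q_i|=(B+i)/(i+1)\leq1+B/(r+1)\leq\kappa$. For fixed $s_1,\dots,s_p$ and $I'_1,\dots,I'_p$, each of the $p$ events in~\eqref{eq:chain} thus has probability at most $\kappa^{R\tau}/N$. These events are independent because they concern different rounds. There are at most $2^\tau$ sequences of rounds, each has $N^p$ choices of $I'_1,\dots,I'_p$, and each choice contributes at most $R$ elements. This proves~\eqref{eq:J}.

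Say that $\bfw$ has a \emph{conflict} if, for some $s$ and $I$, we have $\bfw+\bfe_I\in A_s$ and $I\cap J_s(\bfw+\bfe_I)\neq\emptyset$. For given $s$ and $I$ these two events are independent. A fixed set $J\subseteq[B]$ meets at most $NR|J|/B$ of the sets $I$. Hence a conflict has probability at most
\[
\sum_{s=1}^\tau\sum_I\frac{\delta}{N}\,\PP[I\cap J_s(\boldsymbol 0)\neq\emptyset]\leq\frac{\tau\delta RC_0}{B},
\]
which is at most $\delta/2$ for large $B$.

\emph{The schedule.} For $\bfu\in A$, let $J(\bfu)=J_s(\bfu)$, where $s$ is the first round with $\bfu\in A_s$. Let $W$ consist of the points that have no conflict and are hit in at least $\Lambda$ rounds, so that $\PP[\bfw\in W]\geq1-\delta$. For $\bfw\in W$, take the first $\Lambda$ such rounds $s_1<\dots<s_\Lambda$, and let $I_k$ be the lexicographically first set with $\bfu_k=\bfw+\bfe_{I_k}\in A_{s_k}$.

If $\bfu_k$ belonged to $A_{s'}$ for some $s'<s_k$, then taking $I=I'=I_k$ in the recursion would give $I_k\subseteq J_{s_k}(\bfu_k)$, which is a conflict. Thus $J(\bfu_k)=J_{s_k}(\bfu_k)$, and (S1) holds because $\bfw$ has no conflict. For $i<k$ we have $\bfu_i=\bfu_k-\bfe_{I_k}+\bfe_{I_i}\in A_{s_i}$, so the recursion gives (S2).
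\end{proof}

\subsection{Selecting the Codewords}

For $\bfx\in G^B$, write $\bfh(\bfx)=(h(x_1),\dots,h(x_B))$ and $\bfsig(\bfx)=(\sigma(x_1),\dots,\sigma(x_B))$. By (L1), the label vector $\bfsig(\bfx)$ determines the level vector $\bfh(\bfx)$.

\begin{lemma}\label{lem:select}
Let the integer $\Delta$ be sufficiently large in terms of $R,B,\Lambda,\omega$, and $\delta>0$. Given any graded digraph $G$ with a labeling of width $\omega$, and any $\Lambda$-schedule on $\Z^B$, there is a random set $\C\subseteq\{\bfx\in G^B:\bfh(\bfx)\in A\}$ with the following properties.
\begin{itemize}
\item[(a)] $\PP[\bfx\in\C]\leq(1+\delta)/(\Lambda\Delta^R)$ for every $\bfx$.
\item[(b)] If $\bfh(\bfy)\in W$ and every $y_j$ is active with $|\out(y_j)|\geq\Delta$, then $\PP[\bfy\text{ is not covered by }\C]\leq\Lambda^{-1/2}+\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $D=\Delta^R$ and $\theta=(1+\delta)/\Lambda$. For each $y\in G$, fix a subset $\out^*(y)\subseteq\out(y)$ of size $\min\{\Delta,|\out(y)|\}$. Call $\bfx\in G^B$ a \emph{candidate} if $\bfu=\bfh(\bfx)$ lies in $A$. The \emph{rank} of $\bfx$, and of its label vector, is $|J(\bfu)|$. The \emph{view} of $\bfx$ consists of $\bfsig(\bfx)$ and the coordinates $x_j$ with $j\in J(\bfu)$.

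\emph{Step 1: Rivals.} Say that $\bfu'$ \emph{precedes} $\bfu$ if $\bfu'=\bfw+\bfe_{I'}$ and $\bfu=\bfw+\bfe_I$ for some $\bfw\in W$ whose list has $I'$ before $I$. By (S1) and (S2),
\begin{equation}\label{eq:disjoint}
I,\ I',\ J(\bfu')\text{ are pairwise disjoint},\qquad I'\cup J(\bfu')\subseteq J(\bfu).
\end{equation}
In particular $|J(\bfu')|<|J(\bfu)|$. Since $\bfu-\bfu'=\bfe_I-\bfe_{I'}$, the pair $(\bfu,\bfu')$ determines $I$, $I'$, and $\bfw$. At most $N\Lambda$ points precede a given $\bfu$.

A candidate $\bfx'$ is a \emph{rival} of a candidate $\bfx$ if $\bfu'=\bfh(\bfx')$ precedes $\bfu=\bfh(\bfx)$ and, with $I,I'$ as above,
\begin{equation}\label{eq:rival}
\begin{aligned}
x'_j&\in\out^*(x_j)&&\text{for }j\in I',\\
x'_j&=x_j&&\text{for }j\in J(\bfu'),\\
\sigma(x'_j)&\in\pred(\sigma(x_j))&&\text{for }j\in I,\\
\sigma(x'_j)&=\sigma(x_j)&&\text{for all other }j.
\end{aligned}
\end{equation}
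Rivals of $\bfx$ have smaller rank than $\bfx$. By~\eqref{eq:disjoint}, the set of rivals depends only on the view of $\bfx$. By the second line of~\eqref{eq:rival}, two rivals of $\bfx$ with the same label vector have the same view. Let $\cL(\bfx)$ be the set of label vectors of the rivals of $\bfx$. Property (L3) gives
\begin{equation}\label{eq:count}
|\cL(\bfx)|\leq N\Lambda\omega^RD.
\end{equation}

\emph{Step 2: The random code.} Assign to each label vector $\bfa$ an independent exponential random variable $\xi(\bfa)$ of mean $1$. By induction on the rank, define for every candidate $\bfx$
\begin{equation}\label{eq:weights}
f(\bfx)=\prod_{\bfa\in\cL(\bfx)}\zeta(\bfx^{\bfa}),\qquad
\zeta(\bfx)=\mathbf 1\!\left[\xi(\bfsig(\bfx))>\frac{\theta f(\bfx)}{D}\right]\exp\!\left(\frac{\theta f(\bfx)}{D}\right),
\end{equation}
where $\bfx^{\bfa}$ is any rival of $\bfx$ with label vector $\bfa$, and an empty product equals $1$. Inductively, candidates with the same view have the same $f$ and the same $\zeta$, so the choice of $\bfx^{\bfa}$ is immaterial. Moreover, $f(\bfx)$ involves only variables $\xi(\bfa)$ of rank smaller than that of $\bfx$. We let
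\[
\C=\{\bfx:\bfx\text{ is a candidate and }\xi(\bfsig(\bfx))\leq\theta f(\bfx)/D\}.
\]

If $\mathcal X$ is any fixed set of candidates with pairwise distinct label vectors, then
\begin{equation}\label{eq:mean}
\E\prod_{\bfx\in\mathcal X}\zeta(\bfx)=1.
\end{equation}
Indeed, take $\bfx\in\mathcal X$ of maximum rank. The variable $\xi(\bfsig(\bfx))$ occurs neither in $f(\bfx)$ nor in any other factor. Integrating over it replaces $\zeta(\bfx)$ by $1$, and~\eqref{eq:mean} follows by induction on $|\mathcal X|$. In particular $\E f(\bfx)=1$. Thus $\PP[\bfx\in\C]=\E[1-\mathrm{e}^{-\theta f(\bfx)/D}]\leq\theta/D$, which is (a).

We also need a bound on the weights. Define the increasing sequence $F_0=1$, $F_{i+1}=\exp(\theta N\Lambda\omega^RF_i)$. By~\eqref{eq:count} and induction, if $\bfx$ has rank $i$, then $f(\bfx)$ and every subproduct of the product defining it are at most $F_i$. All these quantities are therefore at most $F=F_B$, which depends on neither $\Delta$ nor $G$.

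\emph{Step 3: The candidates for one target.} Fix $\bfy$ as in (b). Let $I_1,\dots,I_\Lambda$ be the list of $\bfw=\bfh(\bfy)$, let $\bfu_k=\bfw+\bfe_{I_k}$, and put
\[
X_k=\{\bfx: x_j\in\out^*(y_j)\text{ for }j\in I_k,\ x_j=y_j\text{ for }j\notin I_k\}.
\]
Each $X_k$ consists of $D$ candidates, all of which cover $\bfy$. The points $\bfu_k$ are distinct, so by (L2) all members of $X_1\cup\dots\cup X_\Lambda$ have distinct label vectors. Let
\[
Y_k=\prod_{\bfx\in X_1\cup\dots\cup X_k}\zeta(\bfx),\qquad Y_0=1.
\]

If $\bfx\in X_k$ and $i<k$, then every $\bfx'\in X_i$ satisfies~\eqref{eq:rival} with $I=I_k$ and $I'=I_i$. Here the third line holds because, for $j\in I_k$, the vertex $x'_j=y_j$ is active and $y_j\to x_j$. The other lines follow from~\eqref{eq:disjoint}. Consequently, for $\bfx\in X_k$,
\begin{equation}\label{eq:factor}
f(\bfx)=Y_{k-1}\,g(\bfx),\qquad g(\bfx)=\prod_{\bfa\in\cL'(\bfx)}\zeta(\bfx^{\bfa}),
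\end{equation}
where $\cL'(\bfx)=\cL(\bfx)\setminus\bfsig(X_1\cup\dots\cup X_{k-1})$.

We claim that, for each $\bfx\in X_k$, at most $R(1+\omega^2)D/\Delta$ candidates $\bfz\in X_k$ satisfy $\cL'(\bfx)\cap\cL'(\bfz)\neq\emptyset$. Let $\bfa$ lie in this intersection. Its level vector $\bfu'$ precedes $\bfu_k$, and the associated sets $I,I'$ are the same for $\bfx$ and for $\bfz$. There are two cases.
\begin{itemize}
\item Suppose that $I\neq I_k$, and take $j\in I_k\setminus I$. By (S1) and~\eqref{eq:disjoint}, we have $j\notin I'\cup J(\bfu')$. The last line of~\eqref{eq:rival} gives $\sigma(x_j)=a_j=\sigma(z_j)$, so $z_j=x_j$ by (L2).
\item Suppose that $I=I_k$. Then the point of $W$ determined by $(\bfu_k,\bfu')$ is $\bfw$, so $I'=I_i$ for some $i<k$. By~\eqref{eq:rival}, we have $a_j\in\sigma(\out^*(y_j))$ for $j\in I_i$ and $a_j=\sigma(y_j)$ for $j\notin I_i\cup I_k$. As $\bfa\notin\bfsig(X_i)$, there is $j\in I_k$ with $a_j\neq\sigma(y_j)$. This label lies in both $\pred(\sigma(x_j))$ and $\pred(\sigma(z_j))$. Given $\bfx$ and $j$, there are at most $\omega$ possibilities for $a_j$ by (L3), and each allows at most $\omega$ values of $z_j$ by (L4).
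\end{itemize}
In either case, for some $j\in I_k$ the vertex $z_j$ lies in a set of size at most $1+\omega^2$ that is determined by $\bfx$ and $j$. The claim follows.

By~\eqref{eq:mean}, we have $\E g(\bfx)=1$, and $\E[g(\bfx)g(\bfz)]=1$ whenever $\cL'(\bfx)$ and $\cL'(\bfz)$ are disjoint. Since $0\leq g\leq F$, the average $\bar g_k=D^{-1}\sum_{\bfx\in X_k}g(\bfx)$ has mean $1$ and variance at most $F^2R(1+\omega^2)/\Delta$. For large $\Delta$, Chebyshev's inequality shows that with probability at least $1-\delta$,
\begin{equation}\label{eq:good}
\bar g_k\geq\frac1{1+\delta}\qquad\text{for all }k\in[\Lambda].
\end{equation}

\emph{Step 4: The probability of a miss.} Suppose that~\eqref{eq:good} holds and that $\bfy$ is not covered. Then all the indicators in the factors $\zeta(\bfx)$ with $\bfx\in X_1\cup\dots\cup X_\Lambda$ equal $1$. By~\eqref{eq:weights} and~\eqref{eq:factor},
\[
Y_k=Y_{k-1}\exp(\theta\,\bar g_kY_{k-1})\geq Y_{k-1}\left(1+\frac{Y_{k-1}}{\Lambda}\right).
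\]
So the $Y_k$ increase, and $1/Y_{k-1}-1/Y_k\geq1/(\Lambda+Y_{k-1})$. If $Y_\Lambda<\sqrt\Lambda$, then summing over $k$ gives
\[
\frac1{Y_\Lambda}\leq1-\frac{\Lambda}{\Lambda+\sqrt\Lambda}=\frac1{\sqrt\Lambda+1},
\]
a contradiction. Hence $Y_\Lambda\geq\sqrt\Lambda$. On the other hand, $\E Y_\Lambda=1$ by~\eqref{eq:mean}, so Markov's inequality gives $\PP[Y_\Lambda\geq\sqrt\Lambda]\leq\Lambda^{-1/2}$. Adding the probability that~\eqref{eq:good} fails proves (b).
\end{proof}

It remains to choose the parameters in the right order.

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Fix a small $\delta>0$. Take $\Lambda$ from Lemma~\ref{lem:schedule}, and then fix $B$ large enough for that lemma and for $N\geq(1-\delta)B^R/R!$. Take $\omega$ from Lemma~\ref{lem:labels} with $\gamma=\delta/B$. For large $M$, put
\[
m=\lfloor M/B\rfloor,\qquad G=\Gamma^m,\qquad\Delta=\lfloor(1-\delta)dm\rfloor.
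\]
Draw the schedule and the labeling of $G$. Since $\Delta\to\infty$ while $B$, $\Lambda$, and $\omega$ stay fixed, we may then draw $\C\subseteq G^B$ from Lemma~\ref{lem:select}. For every $\bfx\in G^B$,
\[
\PP[\bfx\in\C]\leq\frac{(1+6\delta)\Lambda}{N}\cdot\frac{1+\delta}{\Lambda\Delta^R}\leq(1+O_R(\delta))\frac{R!}{(dM)^R}.
\]

Now draw $\bfy\in G^B$ independently from $\nu^{mB}$. The probability that $\bfh(\bfy)\notin W$ is at most $\delta$, and so is the probability that some $y_j$ is inactive. Each $|\out(y_j)|$ is a sum of $m$ independent bounded variables of mean $d$. For large $M$, the probability that one of these $B$ sums is below $\Delta$ is also at most $\delta$. By Lemma~\ref{lem:select}(b) and $\Lambda\geq\delta^{-2}$, the vertex $\bfy$ is uncovered with probability at most $5\delta$.

Extend $\C$ to $\Gamma^M$ by leaving the last $M-mB$ coordinates unrestricted, and let $U\subseteq\Gamma^M$ be the uncovered set. Covering in $G^B$ implies covering in $\Gamma^{mB}$, so
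\[
\E\left[\frac{(dM)^R}{R!}\,\nu^M(\C)+\frac{\nu^M(U)}{\sqrt\delta}\right]\leq1+O_R(\sqrt\delta).
\]
Some outcome satisfies this bound. If $\delta$ is small enough in terms of $R$ and $\epsilon$, that outcome has both required properties.
\end{proof}

\section{Insertion/Deletion-Covering Codes}\label{sec:codes}

\subsection{Codes of Asymptotic Density One}

We can now state our main result.

\begin{thm}\label{thm:main}
For all fixed $q\geq2$ and $R\geq1$, as $n\to\infty$,
\[
\KI^q(n,R)=(1+o(1))\frac{R!\,q^{n+R}}{(q-1)^Rn^R},
\qquad
\KD^q(n,R)=(1+o(1))\frac{R!\,q^{n}}{(q-1)^Rn^R}.
\]
\end{thm}

In the notation of~\cite{LRSY}, the theorem says that $\mu_\mathsf{I}^{q,*}(R)=\mu_\mathsf{D}^{q,*}(R)=1$. To handle both cases at once, put
\[
(\K(n),\,R',\,\alpha)=
\begin{cases}
(\KI^q(n,R),\ R,\ (q-1)/q)&\text{for insertion-covering codes},\\
(\KD^q(n,R),\ -R,\ q-1)&\text{for deletion-covering codes}.
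\end{cases}
\]
Targets then have length $n+R'$, and we must show that $\K(n)\leq(1+o(1))R!\,q^n/(\alpha n)^R$. We first obtain an almost-covering code from Theorem~\ref{thm:product}. For this we use the standard device of cutting a word at the occurrences of a rare marker, so that most edits affect only one piece. We then complete the code recursively.

\begin{lemma}\label{lem:almost}
For every $\epsilon>0$ and all sufficiently large $n$, there is a set $S\subseteq\Sigma_q^n$ with $|S|\leq(1+\epsilon)R!\,q^n/(\alpha n)^R$ that covers all but at most $\epsilon q^{n+R'}$ words of length $n+R'$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and an integer $k\geq2$ to be chosen below. A \emph{block} is a word that ends with $0^k$ and has no other occurrence of $k$ consecutive zeros. Reading a uniformly random infinite sequence until $0^k$ first appears produces each block $b$ with probability $q^{-\len b}$. The mean length of this block is the familiar waiting time $\lambda=q+q^2+\dots+q^k$.

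Call $(b,b')$ an \emph{edit pair} if both words are blocks and $b'$ is obtained from $b$ by one insertion. Given a block $b$, insert a symbol $a\neq b_i$ just before position $i$, where $1\leq i\leq\len b-k$. The resulting $(q-1)(\len b-k)$ words are distinct, because each first differs from $b$ at position $i$, where it has the symbol $a$. All of them end with $0^k$. Such a word fails to be a block only if the inserted symbol belongs to an occurrence of $0^k$. In that case $a=0$, and $b_i$ is a nonzero symbol immediately preceded by $0^{k-1}$.

While the random block is being read, a symbol that follows $0^{k-1}$ ends the block with probability $1/q$ and is nonzero otherwise. The expected number of failing insertions is therefore at most $q-1$, and
\[
\sum_{\text{edit pairs }(b,b')}q^{-\len b}\geq(q-1)(\lambda-k-1).
\]
Choose $k$ with $k+1<\delta\lambda$. Then choose $L$ so that the edit pairs with $\len{b'}\leq L$ already contribute at least $(1-\delta)(q-1)\lambda$ to this sum.

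Let $\Gamma$ consist of the blocks of length at most $L$ and the words of length $L$ with no occurrence of $0^k$. Every infinite sequence has exactly one prefix in $\Gamma$. A uniformly random sequence thus splits into independent pieces from $\Gamma$, with distribution $\nu(b)=q^{-\len b}$ and mean length at most $\lambda$. Each edit pair $(b,b')$ with $\len{b'}\leq L$ gives one edge of $\Gamma$. For deletion-covering codes the edge is $b\to b'$ and the level is the length. For insertion-covering codes the edge is $b'\to b$ and the level is minus the length. Since $\nu(b')=\nu(b)/q$, the mean out-degree satisfies $d\geq(1-\delta)\alpha\lambda$ in both cases.

Let $M=\lfloor(1-\delta)n/\lambda\rfloor$, and take $\C\subseteq\Gamma^M$ from Theorem~\ref{thm:product} with $\delta$ in place of $\epsilon$. Let $S$ be the set of words of length $n$ that begin with the concatenation $x_1\cdots x_M$ for some $\bfx\in\C$. Then
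\[
|S|\leq q^n\nu^M(\C)\leq(1+O_R(\delta))\frac{R!\,q^n}{(\alpha n)^R}.
\]

Regard a uniformly random target as the first $n+R'$ symbols of a random infinite sequence, and let $\bfy\in\Gamma^M$ consist of the first $M$ pieces of that sequence. By the law of large numbers, these pieces have total length at most $n+R'$ with probability $1-o(1)$. So with probability at least $1-2\delta$, the target has the form $y_1\cdots y_M\bfz$ and some $\bfx\in\C$ covers $\bfy$. The word $x_1\cdots x_M\bfz$ then has length $n$, belongs to $S$, and covers the target. Taking $\delta$ small enough proves the lemma.
\end{proof}

The last step is the recursion of~\cite{CEK,KSV}, in the form given for one insertion in~\cite[Lemma 7]{LRSY}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu(n)=\K(n)(\alpha n)^R/(R!\,q^n)$. By Theorem~\ref{thm:lower}, it suffices to prove that $\limsup\mu(n)\leq1$. Fix $0<\beta<1/4$ and put $\epsilon=\beta^{R+1}$. For large $n$, let $n_2=\lfloor\beta n\rfloor$ and $n_1=n-n_2-R'$. Take $S\subseteq\Sigma_q^{n_1}$ from Lemma~\ref{lem:almost}, let $T\subseteq\Sigma_q^{n_1+R'}$ be the set of words that it misses, and let $\C_2$ be an optimal covering code of length $n_2$. Consider the code
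\[
\big(S\otimes\Sigma_q^{n_2+R'}\big)\cup(T\otimes\C_2)\subseteq\Sigma_q^n.
\]

Write a target as $\bfy\bfz$ with $\len\bfy=n_1+R'$ and $\len\bfz=n_2+R'$. If $\bfy\notin T$, then the first part of the code covers the target through edits in $\bfy$. If $\bfy\in T$, then the second part covers it through edits in $\bfz$. Hence $\K(n)\leq|S|q^{n-n_1}+\epsilon q^{n-n_2}\K(n_2)$, and for large $n$ we obtain
\[
\mu(n)\leq(1+\epsilon)\Big(\frac n{n_1}\Big)^R+\epsilon\Big(\frac n{n_2}\Big)^R\mu(n_2)
\leq\frac{1+2\beta}{(1-\beta)^R}+2\beta\,\mu(\lfloor\beta n\rfloor).
\]
As $2\beta<1$, induction shows that $\mu(n)$ is bounded. Taking upper limits gives
\[
\limsup_{n\to\infty}\mu(n)\leq\frac{1+2\beta}{(1-2\beta)(1-\beta)^R},
\]
and the theorem follows by letting $\beta\to0$.
\end{proof}

\subsection{Tur\'an Systems and Asymmetric Covering Codes}

Let $\K^+(n,R)$ be the minimum size of a binary code of length $n$ from which every word can be obtained by changing at most $R$ ones of a codeword to zeros. Cooper, Ellis, and Kahng~\cite{CEK} determined its order of magnitude for fixed $R$. Known reductions from~\cite{PVZ,GKPW} turn Theorem~\ref{thm:main} into exact asymptotics for this quantity and for Tur\'an densities.

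\begin{corollary}\label{cor:turan}
For every fixed $R\geq1$,
\[
\lim_{r\to\infty}\binom{r+R}{R}\,t(r+R,r)=1
\qquad\text{and}\qquad
\K^+(n,R)=(1+o(1))\frac{R!\,2^{n+R}}{n^R}.
\]
\end{corollary}

\begin{proof}
Let $\C\subseteq\Sigma_q^r$ be an optimal $R$-insertion-covering code. Give the elements of an ordered ground set independent uniform symbols from $\Sigma_q$, and keep the $r$-subsets whose symbols, read in order, form a codeword. Every $(r+R)$-subset contains a kept set, and each $r$-subset is kept with probability $|\C|/q^r$. Thus $t(r+R,r)\leq\KI^q(r,R)/q^r$, and Theorem~\ref{thm:main} yields
\[
\limsup_{r\to\infty}\binom{r+R}{R}\,t(r+R,r)\leq\Big(\frac q{q-1}\Big)^R.
\]
Since $q$ is arbitrary and the product on the left is always at least $1$, the first claim follows.

By~\cite[Lemma 2.1]{GKPW}, we have $\K^+(n,R)\leq(\mu+o(1))R!\,2^{n+R}/n^R$, where $\mu$ is the upper limit just shown to equal $1$. Conversely, all but $o(2^n)$ words have weight at most $n/2+n^{2/3}$. A codeword that covers one of them has weight at most $n/2+n^{2/3}+R$, so it covers at most $(1+o(1))(n/2)^R/R!$ words. This gives the matching lower bound.
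\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that insertion-covering and deletion-covering codes meet the sphere-covering bounds asymptotically, for every fixed alphabet and radius. The same holds for Tur\'an $(r+R,r)$-systems and for asymmetric binary covering codes.

Several questions remain. Our proof needs extremely large lengths, because the constant $F$ in Lemma~\ref{lem:select} is an iterated exponential. For moderate $n$ it therefore does not replace the single-insertion bound of~\cite{LRSY}, which holds at every length, and the true rate of convergence is unknown. Our codes are also not explicit, and we do not know how fast $R$ may grow with $n$ while the density still tends to $1$. Finally, the labels rely on every edit moving the level in the same direction. Substitutions are reversible, so the argument does not apply to Hamming covering codes of general radius.

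\end{document}
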